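\documentclass[reqno,12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\hb}{\hbar}
\newcommand{\ls}{\lesssim}
\newcommand{\na}{\nabla}
\newcommand{\FS}{\mathfrak S}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\U}{\mathcal U^\hbar}
\newcommand{\Wig}{\mathbf{Wig}^\hbar}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ac}{{\rm ac}}
\newcommand{\sg}{{\rm s}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textbf{#1}}}

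\title[Semi-classical limit of modified scattering states]{Semi-classical limit of modified scattering states for the Coulomb Hartree equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the three-dimensional Hartree equation with the repulsive Coulomb interaction in the semi-classical regime, for mixed states of arbitrary size. Assuming only bounds on the operator norm, the mass, the energy and the variance, we prove modified scattering with a weak rate of convergence that is independent of $\hb$. We then show that the limits $\hb\to0$ and $t\to\infty$ commute. For every compactly supported $C^1$ classical datum, the Wigner transforms of the modified profiles converge to the modified profile of the Vlasov--Poisson solution, strongly in $L^p_{\rm loc}$ for $p<2$ and uniformly in $t\in[1,\infty]$. In particular, the quantum scattering states converge to the classical one. The convergence holds in $L^2(\R^6)$ if and only if the classical distribution of asymptotic velocities is absolutely continuous, and we verify this condition for all axisymmetric data. The proof uses no pointwise decay. It rests on the pseudo-conformal law, a trace-norm commutator estimate for rough phases, and an analysis of typical classical trajectories.
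\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setup of the problem}
The subject of this paper is the Hartree equation with the repulsive Coulomb interaction,
\begin{equation}\label{NLH}\tag{NLH}
i\hb\partial_t\gamma^\hb=\Big[-\frac{\hb^2}{2}\Delta+V^\hb,\gamma^\hb\Big],\qquad V^\hb=w*\rho^\hb,\qquad w(x)=\frac1{4\pi|x|}.
\end{equation}
Here $\hb\in(0,1]$, $\gamma^\hb(t)$ is a nonnegative trace class operator on $L^2(\R^3)$, and $\rho^\hb(t,x)=h^3\gamma^\hb(t,x,x)$ with $h:=2\pi\hb$. Its classical counterpart is the Vlasov--Poisson equation
\begin{equation}\label{VP}\tag{VP}
\partial_tf+\xi\cdot\na_xf-\na V\cdot\na_\xi f=0,\qquad V=w*\rho_f,\qquad\rho_f=\int f\,d\xi .
\end{equation}
The two unknowns are compared through the Wigner transform
\[
\Wig[\gamma](x,\xi)=\int_{\R^3}\gamma\Big(x+\frac z2,x-\frac z2\Big)e^{-iz\cdot\xi/\hb}\,dz .
\]
On bounded time intervals, solutions of \eqref{NLH} converge to solutions of \eqref{VP} as $\hb\to0$; see \cite{LP,MM,LS}.

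For small data, the behavior as $t\to\infty$ is well understood. At fixed $\hb$, modified scattering was proved in \cite{HN} for rank one and in \cite{NY} for infinite rank. For \eqref{VP}, see \cite{BD,CK,IPWW}. For short-range interactions, Hadama and Hong \cite{HH} obtained decay estimates uniform in $\hb$, and deduced that quantum scattering states converge weakly to classical ones. Smith \cite{Sm} proved strong convergence near homogeneous equilibria for integrable interactions. See also \cite{Str,Cav} for recent related work. Hadama \cite{H} proved the uniform decay $\|\rho^\hb(t)\|_{L^\infty}\ls\langle t\rangle^{-3}$ for small data and smooth long-range interactions, and asked whether \emph{modified} scattering states have a semi-classical limit.

Much less is available for large data. The pseudo-conformal law gives decay at a slower rate than that of free solutions \cite{HO,IZL,IR,Pe}. For \eqref{VP}, sharp decay and asymptotics are known under spherical symmetry \cite{Ho,Pa}. To our knowledge, the published results on the semi-classical limit of scattering states all require smallness. We answer the question of \cite{H} \emph{for the exact Coulomb interaction and for data of any size}.

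\subsection{Main results}
Write $\|A\|_{\FS^r_\hb}=h^{3/r}\|A\|_{\FS^r}$ for the scaled Schatten norms, and $\U(t)=e^{it\hb\Delta/2}$. For $M\ge1$, our class of initial data is
\[
\CD^\hb_M:=\Big\{\gamma:\ 0\le\gamma\le M,\quad h^3\Tr\big[(1+|x|^2-\hb^2\Delta)\gamma\big]\le M\Big\}.
\]
Let $\CT$ be the set of functions $a(x,\xi)$ whose Fourier transform in $x$ lies in $C_c^\infty(\R^6)$. It is dense in $L^2(\R^6)$. Narrow convergence of measures means convergence against bounded continuous functions.

\begin{theorem}[Uniform modified scattering]\label{th:1}
Let $M\ge1$, $\hb\in(0,1]$, and let $\gamma^\hb$ solve \eqref{NLH} with $\gamma^\hb(0)\in\CD^\hb_M$.
\begin{enumerate}
\item As $t\to\infty$, $t^3\rho^\hb(t,t\xi)$ converges narrowly to a measure $\mu^\hb$. With $\Phi^\hb:=w*\mu^\hb$,
\[
\|\na\Phi^\hb\|_{L^2}+\sup_{t\ge1}t^{1/4}\big\|t^2(\na V^\hb)(t,t\xi)-\na\Phi^\hb(\xi)\big\|_{L^{6/5}_\xi}\le C(M).
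\]
\item The modified profile
\[
\gamma^\hb_\sharp(t):=e^{\frac i\hb(\log t)\Phi^\hb(-i\hb\na)}\,\U(t)^*\gamma^\hb(t)\,\U(t)\,e^{-\frac i\hb(\log t)\Phi^\hb(-i\hb\na)}
\]
converges in trace norm to an operator $\gamma^\hb_+$ as $t\to\infty$.
\item For every $a\in\CT$ and $t\ge1$,
\begin{equation}\label{eq:rate}
\Big|\iint\big(\Wig[\gamma^\hb_\sharp(t)]-\Wig[\gamma^\hb_+]\big)\,a\,dx\,d\xi\Big|\le C(M,a)\,\frac{\log(2t)}{t^{1/6}} .
\end{equation}
\end{enumerate}
The constants $C(M)$ and $C(M,a)$ do not depend on $\hb$.
\end{theorem}

We put $\gamma^\hb_\sharp(\infty):=\gamma^\hb_+$. The next theorem is the main result.

\begin{theorem}[The two limits commute]\label{th:2}
Let $0\le f_0\in C^1_c(\R^6)$, and let $f$ be the global classical solution of \eqref{VP}. Then $t^3\rho_f(t,t\xi)$ converges narrowly to a measure $\mu=\mu_\ac+\mu_\sg$ (Lebesgue decomposition). With $\Phi:=w*\mu$, the modified profile
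\[
f_\sharp(t,x,\xi):=f\big(t,x+t\xi+(\log t)\na\Phi(\xi),\xi\big)
\]
converges in $L^p_{\rm loc}(\R^6)$, $p<\infty$, to a function $f_+=:f_\sharp(\infty)$, and $\int f_+\,dx=\mu_\ac$.

Suppose that $\gamma^\hb(0)\in\CD^\hb_M$ for some $M$, and that $\Wig[\gamma^\hb(0)]\to f_0$ in $L^2(\R^6)$ as $\hb\to0$. Then $\mu^\hb\to\mu$ narrowly, and the following hold.
\begin{enumerate}
\item For every $1\le p<2$ and every bounded set $\Omega\subset\R^6$,
\begin{equation}\label{eq:main}
\lim_{\hb\to0}\ \sup_{1\le t\le\infty}\big\|\Wig[\gamma^\hb_\sharp(t)]-f_\sharp(t)\big\|_{L^p(\Omega)}=0 .
\end{equation}
In particular, $\Wig[\gamma^\hb_+]\to f_+$ in $L^p_{\rm loc}$.
\item The limit \eqref{eq:main} holds in the norm of $L^2(\R^6)$ if and only if $\mu_\sg=0$.
\item We have $\mu_\sg=0$ if $f_0$ is axisymmetric, that is, $f_0(Rx,R\xi)=f_0(x,\xi)$ for all rotations $R$ about the $x_3$-axis.
\end{enumerate}
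If the initial data converge only weakly in $L^2$, then $\Wig[\gamma^\hb_\sharp(t)]-f_\sharp(t)\to0$ weakly in $L^2$, uniformly in $t\in[1,\infty]$.
\end{theorem}

\begin{remark}
No commutator bounds are imposed on $\gamma^\hb(0)$, so Theorem \ref{th:1} applies to Slater determinants. For every $f_0$, the Toeplitz quantizations of $f_0$ satisfy the assumptions of Theorem \ref{th:2}. In (3), only the limit $f_0$ has to be symmetric.
\end{remark}

\begin{remark}
The phase in \cite{H} is $\hb^{-1}\int_0^tV^\hb(\tau,\tau\xi)\,d\tau$. By \eqref{eq:field} below, its difference from $\hb^{-1}(\log t)\Phi^\hb$ converges as $t\to\infty$. The rate of modified scattering obtained in \cite{H} depends on $\hb$, whereas \eqref{eq:rate} is uniform. If $\mu_\sg=0$, Theorem \ref{th:2} also gives uniformity in norm:
$\lim_{t\to\infty}\limsup_{\hb\to0}\|\gamma^\hb_\sharp(t)-\gamma^\hb_+\|_{\FS^2_\hb}=0$.
\end{remark}

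\begin{remark}\label{rmk:open}
We do not prove the pointwise decay $t^{-3}$ for large data, and we give no rate in $\hb$. We do not know whether $\mu_\sg=0$ for every non-symmetric $f_0$. If it is not, then $f_+$ misses exactly the mass of $\mu_\sg$. Statement (1) holds in either case. Besides the axisymmetric case, $\mu_\sg=0$ whenever $\|\rho_f(t)\|_{L^\infty}\ls t^{-3}$, for example for small data \cite{BD}.
\end{remark}

\subsection{Importance of the problem}
The theorems say that the diagram proposed in \cite{H},
\[
\begin{tikzcd}[column sep=large,row sep=large]
\gamma^\hb(0)\arrow[r,"\text{solve}"]\arrow[d,"\hb\to0"']&\gamma^\hb_\sharp(t)\arrow[r,"t\to\infty"]\arrow[d,"\hb\to0"']&\gamma^\hb_+\arrow[d,"\hb\to0"]\\
f_0\arrow[r,"\text{solve}"]&f_\sharp(t)\arrow[r,"t\to\infty"]&f_+
\end{tikzcd}
\]
commutes with no restriction on the size of the data. The error bounds in the finite-time theory grow with time, so they carry no information on the right-hand column. Our main contributions are the uniform bound \eqref{eq:rate} and the right vertical arrow. We also prove all that is needed about the horizontal arrows.

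The repulsive sign is essential. With attraction there are localized steady states, and these do not scatter.

\subsection{Difficulties of the problem}
The arguments of \cite{HH,H} are bootstraps on the optimal decay of the density. In \cite{H}, the derivatives of the density must decay as well. For large data we have only the pseudo-conformal law, which allows $|x-t\xi|$ to be of size $t^{1/2}$. It controls $\Phi^\hb$ only in $\dot H^1$. Hence the phase correction is not a Fourier integral operator with uniform bounds, and the boundedness of wave operators proved in \cite{H} is unavailable.

There is a further obstacle. Wigner transforms are bounded in $L^2$, but not in $L^\infty$. The rescaled force is also bounded in $L^2$, but we obtain a rate of convergence for it only in $L^p$ with $p<2$. Pairing the two in $L^2$ therefore gives a logarithmically divergent time integral.

\subsection{Ideas and novelties of the proof}
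We work in the frame moving with velocity $x/t$ and test the solution against fixed observables. For short-range scalar equations, this strategy goes back to Tsutsumi and Yajima \cite{TY}.

The key estimate is Lemma \ref{lem:key}. If $B$ is the quantization of $a\in\CT$ and $F$ is a function of the velocity, then
\[
\hb^{-1}\|[F,B]\|_{\FS^1_\hb}\ls\|\na F\|_{L^{6/5}} .
\]
It follows from a decomposition into cubes of side $\hb$, in the spirit of Birman and Solomyak (see \cite[Chapter 4]{Si}), and the Sobolev--Poincar\'e inequality. The trace norm is dual to the operator norm of $\gamma^\hb$, which is conserved. The estimate thus cancels the factor $1/\hb$ and goes below $L^2$ at the same time. It lets us replace the rough phase by a mollified one at a polynomially small cost, which yields \eqref{eq:rate}.

To pass from weak to strong convergence, we compute the $L^2$ defect exactly. We show that almost every classical trajectory associated with $\mu_\ac$ has logarithmic asymptotics. A doubling of variables, related to the commutator argument of DiPerna and Lions \cite{DL}, shows that no $L^2$ norm is lost along these trajectories. The defect is then carried by a null set of velocities, on both the classical and the quantum side. For axisymmetric data, conservation of angular momentum eliminates this set.

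\subsection{Structure of this paper}
Section \ref{sec:pre} contains the a priori bounds, and Section \ref{sec:comm} the commutator estimates. Theorem \ref{th:1} is proved in Section \ref{sec:uniform}. Section \ref{sec:classical} treats \eqref{VP}, and Section \ref{sec:proof} completes the proof of Theorem \ref{th:2}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation and known results}
Implicit constants may depend on $M$ and on a fixed test function. They do not depend on $\hb$, except in Section \ref{subsec:trace}. We often omit the superscript $\hb$, and we write $\|\cdot\|_p$ for $L^p$ norms.

Let $F^\ell$ denote the convolution of $F$ with a fixed smooth radial mollifier, rescaled to have support in $\{|x|\le\ell\}$. By Newton's theorem, $\na w-(\na w)^\ell$ vanishes for $|x|>\ell$. Scaling then gives, for every finite positive measure $\nu$,
\begin{equation}\label{eq:moll}
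\|\na w*\nu-(\na w*\nu)^\ell\|_{6/5}\ls\ell^{1/2}\nu(\R^3),\qquad\|\na(\na w*\nu)^\ell\|_\infty\ls\ell^{-3}\nu(\R^3).
\end{equation}

We use the following standard facts.
\begin{enumerate}
\item[(F1)] For $\gamma(0)=\sum_j\lambda_j|u_j\rangle\langle u_j|\in\CD^\hb_M$, \eqref{NLH} has a unique global finite-energy solution $\gamma(t)=\sum_j\lambda_j|u_j(t)\rangle\langle u_j(t)|$. The $u_j(t)$ are orthonormal, are continuous in $H^1\cap L^2(|x|^2dx)$, and solve $i\hb\partial_tu_j=(-\hb^2\Delta/2+V)u_j$. Conservation of energy and the virial identities hold \cite{BDF,Ch,GV,IZL}.
\item[(F2)] If $0\le\gamma\le M$, then $\|\rho^\hb\|_{5/3}^{5/3}\ls h^3\Tr[-\hb^2\Delta\gamma]$ (Lieb--Thirring \cite{LT}). For $0\le f\le M$, the analogue $\|\rho_f\|_{5/3}^{5/3}\ls\iint|\xi|^2f$ is elementary.
\item[(F3)] For $0\le f_0\in C_c^1$, \eqref{VP} has a unique global $C^1$ solution, with compact support on bounded time intervals \cite{Pf}.
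\item[(F4)] Let $\gamma^\hb(0)\in\CD^\hb_M$ and $\Wig[\gamma^\hb(0)]\rightharpoonup f_0$ in $L^2$. Every sequence $\hb\to0$ has a subsequence along which $\Wig[\gamma^\hb(t)]\rightharpoonup g(t)$ in $L^2$ and $\rho^\hb(t)\to\rho_g(t)$ narrowly, locally uniformly in $t$. Here $g$ is a distributional solution of \eqref{VP} with datum $f_0$ \cite{LP,MM}. It inherits the bounds $0\le g\le M$ and $\iint(1+|\xi|^2)g\ls1$, as one sees from the Husimi transform.
\end{enumerate}

Let $\CF_\hb u(\xi)=h^{-3/2}\int e^{-ix\cdot\xi/\hb}u(x)\,dx$. For an operator $\sigma$ on $L^2(\R^3_\xi)$, set
\[
\Gamma[\sigma](z,\xi):=\hb^3\sigma(\xi+\hb z/2,\xi-\hb z/2).
\]
Then
\begin{equation}\label{eq:wig}
\Wig[\gamma](x,\xi)=\int\Gamma[\CF_\hb\gamma\CF_\hb^*](z,\xi)\,e^{ix\cdot z}dz,\qquad\|\Wig[\gamma]\|_2=\|\gamma\|_{\FS^2_\hb}.
\end{equation}
The last norm is at most $M$ on $\CD^\hb_M$. Moreover, $\Wig[\U(t)^*\gamma\,\U(t)](x,\xi)=\Wig[\gamma](x+t\xi,\xi)$.

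\subsection{The comoving frame}
For $t\ge1$, define
\[
u_j(t,x)=t^{-3/2}e^{i|x|^2/(2\hb t)}v_j(t,x/t),\qquad\sigma(t):=\sum_j\lambda_j|v_j(t)\rangle\langle v_j(t)|,
\]
\[
n_t(\xi):=t^3\rho(t,t\xi),\qquad\Phi_t:=w*n_t=tV(t,t\,\cdot),\qquad\hat y:=i\hb\na_\xi .
\]
Then $n_t$ is the density of $\sigma(t)$, and
\begin{equation}\label{eq:lens}
i\hb\partial_tv_j=\Big(\frac{|\hat y|^2}{2t^2}+\frac{\Phi_t}t\Big)v_j .
\end{equation}
The explicit kernel of $\U(t)$ shows that $\CF_\hb\U(t)^*u_j=i^{3/2}e^{-i|\hat y|^2/(2\hb t)}v_j$. Hence
\begin{equation}\label{eq:profile}
\CF_\hb\gamma_\sharp(t)\CF_\hb^*=e^{\frac i\hb(\log t)\Phi}\,\tilde\sigma(t)\,e^{-\frac i\hb(\log t)\Phi},\qquad\tilde\sigma(t):=e^{-\frac{i|\hat y|^2}{2\hb t}}\sigma(t)e^{\frac{i|\hat y|^2}{2\hb t}} .
\end{equation}
Set $K(t):=h^3\Tr[|\hat y|^2\sigma(t)]=h^3\Tr[|x+it\hb\na|^2\gamma(t)]$. Since $\sigma^2\le M\sigma$,
\begin{equation}\label{eq:HS}
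\|\hat y\,\sigma(t)\|_{\FS^2_\hb}^2\le MK(t).
\end{equation}
For a solution of \eqref{VP}, define $n_t$ and $\Phi_t$ in the same way, and put $K(t):=\iint|x-t\xi|^2f$.

\begin{lemma}\label{lem:apriori}
For $\gamma(0)\in\CD^\hb_M$ and $t\ge1$,
\begin{equation}\label{eq:pc}
\frac{K(t)}t+\|\na\Phi_t\|_2^2+\int_1^\infty\frac{K(\tau)}{\tau^2}d\tau\ls1,\qquad\|n_t\|_{6/5}\ls t^{1/4}.
\end{equation}
The densities $n_t$ converge narrowly to a measure $\mu$ of finite Coulomb energy. With $\Phi=w*\mu$, we have $\|\na\Phi\|_2\ls1$ and
\begin{gather}
\Big|\int\varphi\,(n_t\,d\xi-d\mu)\Big|\ls t^{-1/2}\|\na\varphi\|_\infty,\label{eq:W1}\\
\|\na\Phi_t-\na\Phi\|_{6/5}+\|\Phi_t-\Phi\|_2\ls t^{-1/4}.\label{eq:field}
\end{gather}
The same holds for the solution in {\rm(F3)}, with constants depending on $f_0$.
\end{lemma}

\begin{proof}
Let $I=h^3\Tr[|x|^2\gamma]$, $E=h^3\Tr[-\hb^2\Delta\gamma]$ and $D=\|\na V\|_2^2$. The sum $E+D$ is conserved, and it is bounded by (F2) and the Hardy--Littlewood--Sobolev inequality. The virial identities read $I''=2E+D$ and $K=I-tI'+t^2E$. They give $(K+t^2D)'=tD$, that is, the pseudo-conformal law
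\[
\frac d{dt}\Big(\frac Kt+tD\Big)=-\frac K{t^2}.
\]
Since $tD=\|\na\Phi_t\|_2^2$ and $K(1)+D(1)\ls1$, the first bound in \eqref{eq:pc} follows. By (F2) applied to $\sigma$, $\|n_t\|_{5/3}\ls K^{3/5}$. Interpolating with the mass, we get $\|n_t\|_{6/5}\ls K^{1/4}$ and $\|n_t\|_{3/2}\ls K^{1/2}$.

By \eqref{eq:lens}, $\partial_tn_t=t^{-2}\operatorname{div}J$, where $J=h^3\sum_j\lambda_j\operatorname{Re}(\overline{v_j}\,\hat yv_j)$. The Cauchy--Schwarz and H\"older inequalities give
\[
\|J\|_1\ls K^{1/2}\ls t^{1/2},\qquad\|J\|_{6/5}\le\|n_t\|_{3/2}^{1/2}K^{1/2}\ls t^{3/4}.
\]
The first bound, together with $\int|\xi|^2n_t=I/t^2\ls1$, yields narrow convergence and \eqref{eq:W1}. The second one, with the Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities, yields $\|\partial_t\na\Phi_t\|_{6/5}+\|\partial_t\Phi_t\|_2\ls t^{-5/4}$. This proves \eqref{eq:field}. The bounds on $\na\Phi$ and on the energy of $\mu$ follow by lower semicontinuity. The classical proof is the same, with $J(t,q)=t^3\int t(q-\xi)f(t,tq,\xi)\,d\xi$.
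\end{proof}

Lemma \ref{lem:apriori} contains Theorem \ref{th:1} (1).

\section{Commutator estimates for rough phases}\label{sec:comm}
Fix $a\in\CT$, and let $b(z,\xi)=\int a(x,\xi)e^{ix\cdot z}dx\in C_c^\infty(\R^6)$. Let $B$ be the operator on $L^2(\R^3_\xi)$ with kernel
\[
B(\xi,\xi')=h^{-3}\,b\Big(\frac{\xi'-\xi}\hb,\frac{\xi+\xi'}2\Big).
\]
For a real function $\theta(\xi)$, put $B_\theta:=e^{-i\theta/\hb}Be^{i\theta/\hb}$. By \eqref{eq:wig} and \eqref{eq:profile},
\begin{equation}\label{eq:pair}
\iint\Wig[\gamma_\sharp(t)]\,a\,dx\,d\xi=h^3\Tr\big[\tilde\sigma(t)B_{(\log t)\Phi}\big].
\end{equation}

\subsection{Commutators with functions of the velocity}
\begin{lemma}\label{lem:key}
There is a ball $\Omega_a\subset\R^3$, independent of $\hb$, such that for all $F\in W^{1,6/5}_{\rm loc}$ and all real $\theta$,
\begin{equation}\label{eq:key}
\hb^{-1}\|[F,B_\theta]\|_{\FS^1_\hb}\ls\|\na F\|_{L^{6/5}(\Omega_a)} .
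\end{equation}
If in addition $F$ is real and $0\le\sigma\le M$, then
\begin{equation}\label{eq:switch}
\big|h^3\Tr[\sigma(B_{\theta+F}-B_\theta)]\big|\ls\|\na F\|_{L^{6/5}(\Omega_a)} .
\end{equation}
\end{lemma}

\begin{proof}
Multiplication operators commute with each other, so we may take $\theta=0$ in \eqref{eq:key}. Choose $\zeta\in C_c^\infty$ with $\sum_{\nu\in\mathbb Z^3}\zeta(\cdot-\nu)=1$, and let $B^\nu=\zeta(\xi/\hb-\nu)B$. Only $O(\hb^{-3})$ of these operators are nonzero. Under the unitary change of variables $\xi=\hb(\nu+s)$, the kernel of $B^\nu$ becomes
\[
(2\pi)^{-3}\zeta(s)\,b\Big(s'-s,\hb\nu+\hb\frac{s+s'}2\Big).
\]
This function is supported in the interior of $Q\times Q$ for a fixed cube $Q$, and its derivatives are bounded uniformly in $\hb$ and $\nu$. We expand it in a Fourier series on $Q\times Q$. This gives
\begin{equation}\label{eq:series}
B^\nu=\sum_{k,l}c^\nu_{kl}|e^\nu_k\rangle\langle e^\nu_l|,\qquad\sum_{k,l}|c^\nu_{kl}|\ls1,\qquad|e^\nu_k|=|Q_\nu|^{-1/2}1_{Q_\nu},
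\end{equation}
where $Q_\nu=\hb(\nu+Q)$. Let $F_\nu$ be the mean of $F$ on $Q_\nu$. By \eqref{eq:series} and the Sobolev--Poincar\'e inequality,
\[
\|[F,B^\nu]\|_{\FS^1}=\|[F-F_\nu,B^\nu]\|_{\FS^1}\ls\Big(\frac1{|Q_\nu|}\int_{Q_\nu}|F-F_\nu|^2\Big)^{1/2}\ls\hb\Big(\frac1{|Q_\nu|}\int_{Q_\nu}|\na F|^{6/5}\Big)^{5/6}.
\]
The relevant cubes have bounded overlap and lie in a fixed ball $\Omega_a$. Multiplying by $h^3$, summing over $\nu$ and using H\"older's inequality, we obtain \eqref{eq:key}.

Since $F\in L^2_{\rm loc}$, \eqref{eq:series} shows that $s\mapsto B_{\theta+sF}$ is $C^1$ in trace norm, with derivative $-\frac i\hb[F,B_{\theta+sF}]$. Thus \eqref{eq:switch} follows from \eqref{eq:key}.
\end{proof}

\subsection{Commutators with the kinetic energy}
For an operator $A$, we have the identity
\begin{equation}\label{eq:kin}
\dot A:=\frac i\hb\Big[\frac{|\hat y|^2}2,A\Big]=-\frac12\sum_{j=1}^3\big(\hat y_j[\partial_j,A]+[\partial_j,A]\hat y_j\big).
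\end{equation}

\begin{lemma}\label{lem:kin}
If $\theta$ is smooth and real, and $\sigma$ is self-adjoint, then
\[
\big|h^3\Tr[\sigma\dot B_\theta]\big|\ls\|\hat y\sigma\|_{\FS^2_\hb}\big(1+\|\na^2\theta\|_2\big).
\]
\end{lemma}

\begin{proof}
The kernel of $[\partial_j,B_\theta]$ is $(\partial_{\xi_j}+\partial_{\xi'_j})B_\theta(\xi,\xi')$. In the variables $z=(\xi'-\xi)/\hb$ and $\bar\xi=(\xi+\xi')/2$, its modulus is at most
\[
h^{-3}\Big(|\na_\xi b(z,\bar\xi)|+|z|\,|b(z,\bar\xi)|\int_{-1/2}^{1/2}|\na^2\theta(\bar\xi+s\hb z)|\,ds\Big).
\]
Hence $\|[\partial_j,B_\theta]\|_{\FS^2_\hb}\ls1+\|\na^2\theta\|_2$. Now apply \eqref{eq:kin} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Uniform modified scattering}\label{sec:uniform}
\subsection{Convergence in trace norm}\label{subsec:trace}
We prove Theorem \ref{th:1} (2). In this subsection only, $\hb$ and an index $j$ with $\lambda_j>0$ are fixed, and constants may depend on them. Write $v=v_j$. By \eqref{eq:pc}, $\|\na v(t)\|_2\ls t^{1/2}$, and
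\[
\varepsilon(T)^2:=\int_T^\infty\|\na v(t)\|_2^2\,\frac{dt}{t^2}\to0\quad\text{as }T\to\infty .
\]

\step{Step 1: Weak convergence.}
Let $\Theta^T_t=\int_T^t\Phi_\tau\,d\tau/\tau$, so that $\|\na\Theta^T_t\|_2\ls\log(t/T)$. For $\varphi\in H^1\cap L^\infty$, \eqref{eq:lens} gives
\[
\Big|\frac d{dt}\langle\varphi,e^{i\Theta^T_t/\hb}v(t)\rangle\Big|\ls t^{-2}\|\na v\|_2\big(\|\na\varphi\|_2+\|\varphi\|_\infty\log(t/T)\big).
\]
Therefore $e^{i\Theta_t^T/\hb}v(t)$ has a weak limit $v^T$ in $L^2$. By the Cauchy--Schwarz inequality in time,
\begin{equation}\label{eq:weakT}
|\langle\varphi,v^T-v(T)\rangle|\ls\varepsilon(T)\,T^{-1/2}\big(\|\na\varphi\|_2+\|\varphi\|_\infty\big).
\end{equation}
Changing $T$ multiplies $v^T$ by a function of modulus one. So $\|v^T\|_2$ does not depend on $T$.

\step{Step 2: No loss of norm.}
We use an inequality of Lions \cite{Li}:
\[
h^3\lambda_j\int|v|^3\le\int|v|\,n_t=\int\na|v|\cdot\na\Phi_t\ls\|\na v\|_2 .
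\]
Take $\varphi=v(T)\min(1,T^{1/2}/|v(T)|)$. Then $\|\varphi\|_2\le1$ and $\|\na\varphi\|_2+\|\varphi\|_\infty\ls T^{1/2}$. Also,
\[
\langle\varphi,v(T)\rangle\ge1-T^{-1/2}\int|v(T)|^3\ge1-CT^{-1/2}\|\na v(T)\|_2 .
\]
Since $\varepsilon(1)<\infty$, the last term tends to zero along a sequence $T\to\infty$. By \eqref{eq:weakT}, $\|v^1\|_2\ge1$. Hence $e^{i\Theta^1_t/\hb}v(t)\to v^1$ strongly.

\step{Step 3: Conclusion.}
By \eqref{eq:field}, $\Theta^1_t-(\log t)\Phi$ converges in $L^2$. Thus $e^{i(\log t)\Phi/\hb}v(t)$ converges strongly to a unit vector $v_j^+$. Let $\tilde v=e^{-i|\hat y|^2/(2\hb t)}v$. For $\varphi\in C_c^\infty$,
\[
|\langle e^{-i(\log t)\Phi/\hb}\varphi,\tilde v-v\rangle|\ls t^{-1}\|\na(e^{-i(\log t)\Phi/\hb}\varphi)\|_2\|\na v\|_2\ls t^{-1/2}\log(2t).
\]
So the unit vectors $e^{i(\log t)\Phi/\hb}\tilde v$ converge weakly to $v_j^+$, and therefore strongly. Since $\sum_j\lambda_j<\infty$, the operator in \eqref{eq:profile} converges in trace norm to $\sum_j\lambda_j|v_j^+\rangle\langle v_j^+|$. \qed

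\subsection{The uniform rate}
We prove Theorem \ref{th:1} (3). Let $N(t)$ be the quantity in \eqref{eq:pair}. Fix $T\ge1$. For $T\le t\le2T$, set
\[
\ell=T^{-1/3},\qquad\theta_t=(\log t)\Phi^\ell,\qquad N_\ell(t)=h^3\Tr[\sigma(t)B_{\theta_t}].
\]
Then $\|\na^2\theta_t\|_2\ls\ell^{-1}\log(2T)$.

\step{Step 1: Comparison of $N$ and $N_\ell$.}
By \eqref{eq:switch} and \eqref{eq:moll}, replacing $(\log t)\Phi$ by $\theta_t$ in \eqref{eq:pair} costs $O(\ell^{1/2}\log(2T))$. The operators $e^{-is|\hat y|^2/(2\hb)}\sigma e^{is|\hat y|^2/(2\hb)}$, $0\le s\le1/t$, join $\sigma$ to $\tilde\sigma$, and they all satisfy \eqref{eq:HS}. By Lemma \ref{lem:kin}, replacing $\tilde\sigma$ by $\sigma$ costs $O(t^{-1/2}\ell^{-1}\log(2T))$. Hence
\[
|N(t)-N_\ell(t)|\ls T^{-1/6}\log(2T).
\]

\step{Step 2: Variation of $N_\ell$.}
The operator $B_{\theta_t}$ has a smooth compactly supported kernel, so we can differentiate using \eqref{eq:lens}:
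\[
N_\ell'(t)=\frac1{t^2}h^3\Tr[\sigma\dot B_{\theta_t}]+\frac1th^3\Tr\Big[\sigma\,\frac i\hb[\Phi_t-\Phi^\ell,B_{\theta_t}]\Big].
\]
Apply Lemma \ref{lem:kin} to the first term. For the second, use \eqref{eq:key}, \eqref{eq:moll} and \eqref{eq:field}. We get
\[
|N_\ell'(t)|\ls t^{-3/2}\ell^{-1}\log(2T)+t^{-1}(t^{-1/4}+\ell^{1/2})\ls T^{-7/6}\log(2T).
\]

Together, the two steps give $|N(t)-N(T)|\ls T^{-1/6}\log(2T)$ on $[T,2T]$. Summation over dyadic intervals proves \eqref{eq:rate}, since Section \ref{subsec:trace} identifies the limit. \qed

\section{Asymptotics of the classical flow}\label{sec:classical}
In this section, $f$ is the solution in (F3), and constants may depend on $f_0$. Let $(X(t),\Xi(t))$ be the characteristic starting at $\omega\in\{f_0>0\}$. We equip the set of characteristics with the measure $dm=f_0(\omega)\,d\omega$. The \emph{law} of a function of $\omega$ on a set $\CG$ is the image of $m|_\CG$ under that function.

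Put $q=X/t$, $y=X-t\Xi$, $G_t=\na\Phi_t$ and $G=\na\Phi$. Then
\begin{equation}\label{eq:char}
\frac{dq}{dt}=-\frac y{t^2},\qquad\frac{dy}{dt}=\frac{G_t(q)}t,\qquad\Xi=q-\frac yt,\qquad K=\int|y|^2dm .
\end{equation}
The maps $\omega\mapsto(y,q)$ and $\omega\mapsto(y,\Xi)$ preserve Lebesgue measure. Hence both laws have density at most $\|f_0\|_\infty$. The law of $q(t)$ is $n_t$, and the law of
\[
Z_t:=\big(y(t)-(\log t)G(\Xi(t)),\,\Xi(t)\big)
\]
is $f_\sharp(t)$.

By \eqref{eq:pc}, $e(\omega)^2:=\int_1^\infty|y|^2t^{-2}dt$ is $m$-integrable. So almost every characteristic has an asymptotic velocity $q_\infty$, with
\begin{equation}\label{eq:qinf}
|q(t)-q_\infty|\le e(\omega)\,t^{-1/2}.
\end{equation}
The law of $q_\infty$ is $\mu$, and $\Xi(t)\to q_\infty$ in measure. Also by \eqref{eq:pc}, there is a sequence
\begin{equation}\label{eq:Tn}
T_n\to\infty\quad\text{with}\quad K(T_n)/T_n\to0 .
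\end{equation}
Fix a Lebesgue-null Borel set $S$ carrying $\mu_\sg$, and let $\CA=\{\omega:q_\infty\notin S\}$. The law of $q_\infty$ on $\CA$ is $\mu_\ac$. Let $\lambda$ be the image of $1_{\CA^c}f_0^2\,d\omega$ under $q_\infty$. The measure $\lambda$ is singular, and $\lambda=0$ if and only if $\mu_\sg=0$.

\begin{proposition}\label{prop:classical}
As $t\to\infty$, $f_\sharp(t)$ converges weakly in $L^2$ to a function $f_+$ with $\int f_+dx=\mu_\ac$. Moreover, the image $\mu_2$ of $f_0^2\,d\omega$ under $q_\infty$ satisfies
\begin{equation}\label{eq:mu2}
\mu_2=\Big(\int f_+^2\,dx\Big)d\xi+\lambda .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:axi}
If $f_0$ is axisymmetric, then $\mu_\sg=0$.
\end{proposition}

\subsection{Typical trajectories}
Set $\kappa=1/100$. We call a set $\CG\subset\CA$ \emph{regular} if there is a constant $L$ with the following properties. The law of $q_\infty$ on $\CG$ has density at most $L$, and on $\CG$,
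\[
|q(t)-q_\infty|\le Lt^{-1/2},\qquad|y(t)|\le Lt^\kappa\qquad(t\ge1).
\]

\begin{lemma}\label{lem:regular}
For every $\varepsilon>0$ there is a regular set $\CG$ with $m(\CA\setminus\CG)<\varepsilon$.
\end{lemma}

\begin{proof}
Choose $\Lambda$ so large that
\[
\CG_0=\Big\{\omega\in\CA:\frac{d\mu_\ac}{d\xi}(q_\infty)\le\Lambda,\ e(\omega)\le\Lambda\Big\}
\]
satisfies $m(\CA\setminus\CG_0)<\varepsilon/2$. Constants may now depend on $\Lambda$. For $\delta>0$ and $t\ge T=T_n$, let $P(t)=\delta T^{1/2}(t/T)^\kappa$. Let $\nu_t$ be the law of $q(t)$ on $\CG_0\cap\{|y(t)|\le P(t)\}$.

The density of $\nu_t$ is $O(P^3)$. By \eqref{eq:qinf}, $\nu_t$ gives mass $O(\min(R^3,1))$ to every ball of radius $R\ge\ell:=t^{-1/2}$. For any $x\in\R^3$, the first bound and the case $R=\ell$ of the second give
\[
\int_{|q-x|\le\ell}\frac{d\nu_t(q)}{|q-x|^2}\ls(\ell^3)^{1/3}(P^3)^{2/3}=\ell P^2 .
\]
By the second bound and a dyadic decomposition, the integral over $|q-x|>\ell$ is $O(1)$. Integrating in $x$ against $n_t$, we get
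\[
\int|G_t|\,d\nu_t\ls t^{-1/2}P(t)^2+1 .
\]

Suppose that $|y(T)|\le P(T)/2$ and that $|y|/P$ later reaches $1$. Since $P$ is increasing, \eqref{eq:char} implies
\[
\int_T^\infty1_{\{|y|\le P\}}\frac{|G_t(q(t))|}{tP(t)}\,dt\ge\frac12 .
\]
By Markov's inequality, the characteristics in $\CG_0$ that violate $|y|\le P$ at some time $t\ge T$ have measure at most a constant times
\[
\frac{K(T)}{\delta^2T}+\int_T^\infty\Big(t^{-1/2}P(t)+\frac1{P(t)}\Big)\frac{dt}t\ls\frac{K(T)}{\delta^2T}+\delta+\frac1{\delta T^{1/2}} .
\]
Choose $\delta$ small and then $n$ large, so that this measure is less than $\varepsilon/2$. On $[1,T]$, $y$ is bounded by (F3). The remaining characteristics therefore form a regular set.
\end{proof}

On a regular set, the laws of $q(t)$ and $\Xi(t)$ have bounded mass and density $O(t^{3\kappa})$. In particular,
\begin{equation}\label{eq:L6}
\text{the laws of $q(t)$, $\Xi(t)$ and $q_\infty$ on $\CG$ have $L^6$ norm $O(t^{3\kappa})$.}
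\end{equation}

\begin{lemma}\label{lem:lag}
There is a function $y_\infty$ on $\CA$ such that, for every regular set $\CG$,
\[
y(t)-(\log t)G(q_\infty)\to y_\infty\quad\text{and}\quad Z_t\to Z_\infty:=(y_\infty,q_\infty)\qquad\text{in }L^1(\CG,m).
\]
\end{lemma}

\begin{proof}
Let $r(t)$ be either $q(t)$ or $\Xi(t)$. In both cases, $|r(t)-q_\infty|\ls t^{-1/2}$ on $\CG$. Insert $G^\ell$ with $\ell=t^{-1/7}$. By \eqref{eq:moll} and \eqref{eq:L6},
\[
\int_\CG|G(r(t))-G(q_\infty)|\,dm\ls t^{3\kappa}\ell^{1/2}+\ell^{-3}t^{-1/2}\ls t^{-1/25}.
\]
By \eqref{eq:field} and \eqref{eq:L6}, $\int_\CG|G_t(q(t))-G(q(t))|\,dm\ls t^{3\kappa-1/4}$. Hence
\[
\frac d{dt}\big(y-(\log t)G(q_\infty)\big)=\frac{G_t(q(t))-G(q_\infty)}t
\]
is integrable on $[1,\infty)\times\CG$. This gives the first limit. The second follows from the first display with $r=\Xi$. By Lemma \ref{lem:regular}, $y_\infty$ is defined almost everywhere on $\CA$.
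\end{proof}

\subsection{Proof of Proposition \ref{prop:classical}}\
\par
\step{Step 1: The weak limit.}
Let $f_+$ be the law of $Z_\infty$ on $\CA$. Its $\xi$-marginal is $\mu_\ac$. Let $F$ be a weak $L^2$ limit of $f_\sharp(t)$ along some sequence $t\to\infty$. By Lemmas \ref{lem:regular} and \ref{lem:lag}, $F\ge f_+$ as measures. The $\xi$-marginal of $f_\sharp(t)$ tends to $\mu$, so the marginal of $F$ is at most $\mu$. It is absolutely continuous, and hence it is at most $\mu_\ac$. Therefore $F=f_+$.

Similarly, for bounded continuous $\chi$,
\begin{equation}\label{eq:sq}
\iint\chi(\xi)f_\sharp(t)^2\,dx\,d\xi=\int\chi(\Xi(t))f_0^2\,d\omega\to\int\chi\,d\mu_2 .
\end{equation}
By lower semicontinuity, $(\int f_+^2dx)\,d\xi$ is at most the absolutely continuous part of $\mu_2$. That part is $\mu_2-\lambda$, and its mass is $\int_\CA f_0^2\,d\omega$. So \eqref{eq:mu2} follows once we show, for each regular set $\CG$, that
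\begin{equation}\label{eq:nomix}
\|f_+\|_2^2\ge\int_\CG f_0^2\,d\omega .
\end{equation}

\step{Step 2: A two-point estimate.}
Let $g_t$ be the law of $z(t)=(y(t),q(t))$ on $\CG$, and let $\nu_t$ be its $q$-marginal. Then $0\le g_t\le\|f_0\|_\infty$ and $\|g_t\|_2^2=\int_\CG f_0^2\,d\omega$. For $\delta>0$, let $\CK_t$ be the centered Gaussian probability density on $\R^6$ with standard deviation $\delta$ in $y$ and $\ell(t)=\delta t^{-2/5}$ in $q$. Define
\[
H(t):=\iint\CK_t(z-z')g_t(z)g_t(z')\,dz\,dz'=\iint_{\CG\times\CG}\CK_t\big(z(t,\omega)-z(t,\omega')\big)\,dm\,dm' .
\]
The Fourier transform of $\CK_t$ increases with $t$. So $\partial_t\CK_t$ makes a nonnegative contribution to $H'$, and \eqref{eq:char} gives
\[
H'\ge-\iint\Big(|\na_y\CK_t(z-z')|\frac{|G_t(q)-G_t(q')|}t+|\na_q\CK_t(z-z')|\frac{|y-y'|}{t^2}\Big)g_t(z)g_t(z')\,dz\,dz'.
\]
Bound $g_t(z')$ by $\|f_0\|_\infty$, and use $\|G_t-G_t(\cdot-k)\|_{6/5}\le|k|\,\|\na G_t\|_{6/5}$. By \eqref{eq:pc} and the Calder\'on--Zygmund inequality, $\|\na G_t\|_{6/5}\ls t^{1/4}$. Together with \eqref{eq:L6}, this yields
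\[
H'(t)\ge-C\Big(\frac\ell{\delta t}\|\nu_t\|_6\|\na G_t\|_{6/5}+\frac\delta{\ell t^2}\Big)\ge-Ct^{-11/10},
\]
with $C$ \emph{independent of $\delta$}. Given $T\ge1$, choose $\delta$ so small that $H(T)\ge\|g_T\|_2^2-T^{-1/10}$. Then
\begin{equation}\label{eq:Hlow}
H(t)\ge\int_\CG f_0^2\,d\omega-CT^{-1/10}\qquad(t\ge T).
\end{equation}

\step{Step 3: Conclusion.}
The function $\varphi_t=\CK_t*g_t\ge0$ satisfies $\|\varphi_t\|_2\le\|g_t\|_2$, $|\na_y\varphi_t|\ls\delta^{-1}$ and $|\na_q\varphi_t|\ls\delta^{-1}t^{2/5}$. We use Lemma \ref{lem:lag} and $|q(t)-q_\infty|\ls t^{-1/2}$. As $t\to\infty$ with $\delta$ fixed,
\begin{align*}
H(t)=\int_\CG\varphi_t(z(t))\,dm&=\int_\CG\varphi_t\big(y_\infty+(\log t)G(q_\infty),q_\infty\big)\,dm+o(1)\\
&\le\iint\varphi_t\big(y+(\log t)G(q),q\big)f_+(y,q)\,dy\,dq+o(1)\\
&\le\Big(\int_\CG f_0^2\,d\omega\Big)^{1/2}\|f_+\|_2+o(1).
\end{align*}
Compare this with \eqref{eq:Hlow}, and let $T\to\infty$. We obtain \eqref{eq:nomix}. \qed

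\subsection{Proof of Proposition \ref{prop:axi}}
Write $q_\perp=(q_1,q_2)$ and $\CO_R=\{|q_\perp|>1/R,\ |q|<R\}$. A measure of finite Coulomb energy gives no mass to a line, so $\mu(\R^3\setminus\CO_R)\to0$ as $R\to\infty$. Given $\varepsilon>0$, we can therefore fix $R$ such that
\[
\CG_T=\{\omega:q(t)\in\CO_R\text{ for all }t\ge T\}
\]
has complement of measure less than $\varepsilon$ for all large $T$. Constants may now depend on $R$.

\step{Step 1: Bounds away from the axis.}
By uniqueness, $f(t)$ is axisymmetric. So the third component of $X\wedge\Xi=-q\wedge y$ is conserved, and it is bounded on the support. For $q\in\CO_{2R}$, this confines $y$ to a slab of bounded width. The intersection of such a slab with any ball of radius $P$ has volume $O(P^2)$.

Let $k_t(q)$ be the density of the image of $|y|^2dm$ under $q(t)$. On $\CO_{2R}$, we get $n_t\ls P^2+k_t/P^2$ for all $P>0$, that is, $n_t^2\ls k_t$. Interior elliptic regularity and \eqref{eq:pc} give
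\begin{equation}\label{eq:axiH}
\|\na G_t\|_{L^2(\CO_R)}\ls\|n_t\|_{L^2(\CO_{2R})}+\|G_t\|_2\ls(1+K(t))^{1/2}.
\end{equation}

\step{Step 2: The corrected position stays bounded.}
Let $T=T_n$ and $P=T^{1/2}$. Define
\[
\Psi_t=\int_T^tG_\tau\frac{d\tau}\tau,\qquad\tilde y(t)=y(t)-\Psi_t(q(t)).
\]
Then $\|\Psi_t\|_2\ls\log(t/T)$. By \eqref{eq:char}, $|d\tilde y/dt|\le t^{-2}|y|\,|\na\Psi_t(q)|$.

Let $\nu_t$ be the law of $q(t)$ on $\CG_T\cap\{|\tilde y(t)|\le P\}$. By Step 1, $\|\nu_t\|_\infty\ls P^2$, and so $\|\nu_t\|_2\ls P$. On this set, $|y|\le P+|\Psi_t(q)|$. We have
\[
\int(P+|\Psi_t|)|\na\Psi_t|\,d\nu_t\ls P^2\big(1+\log(t/T)\big)\|\na\Psi_t\|_{L^2(\CO_R)} .
\]
We apply Markov's inequality as in Lemma \ref{lem:regular}, and use \eqref{eq:axiH}. The characteristics in $\CG_T$ for which $|\tilde y|$ exceeds $P$ at some time $t\ge T$ have measure at most a constant times
\begin{align*}
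&\frac{K(T)}{P^2}+P\int_T^\infty\frac{1+\log(t/T)}{t^2}\int_T^t(1+K(\tau))^{1/2}\frac{d\tau}\tau\,dt\\
&\quad\ls\frac{K(T)}T+T^{1/2}\int_T^\infty\frac{1+\log(\tau/T)}{\tau^2}(1+K(\tau))^{1/2}d\tau\\
&\quad\ls\frac{K(T)}T+\Big(\int_T^\infty\frac{1+K(\tau)}{\tau^2}d\tau\Big)^{1/2}.
\end{align*}
By \eqref{eq:pc} and \eqref{eq:Tn}, this measure is less than $\varepsilon$ for large $n$.

\step{Step 3: Conclusion.}
Outside a set of characteristics of measure $2\varepsilon$, the law of $q(t)$ has density $O(P^2)$ for all $t\ge T$. The same bound then holds for the law of $q_\infty$. Thus $\mu_\sg(\R^3)\le2\varepsilon$, and $\varepsilon$ is arbitrary. \qed

\section{Proof of the main result}\label{sec:proof}
\subsection{Weak convergence, uniformly in time}
In this subsection, we assume only that $\gamma^\hb(0)\in\CD^\hb_M$ and $\Wig[\gamma^\hb(0)]\rightharpoonup f_0$ in $L^2$.

\begin{proposition}\label{prop:weak}
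We have $\mu^\hb\to\mu$ narrowly. If $\hb_n\to0$ and $t_n\to t$ in $[1,\infty]$, then
\[
W_n:=\mathbf{Wig}^{\hb_n}[\gamma^{\hb_n}_\sharp(t_n)]\rightharpoonup f_\sharp(t)\quad\text{in }L^2(\R^6).
\]
\end{proposition}

\begin{proof}\
\par
\step{Step 1: Bounded times.}
We show that the limit $g$ in (F4) equals $f$, by the weak--strong argument of \cite{LS}. The difference $d=g-f$ solves
\[
\partial_td+\xi\cdot\na_xd-\na V_g\cdot\na_\xi d=\na(V_g-V)\cdot\na_\xi f,\qquad V_g=w*\rho_g .
\]
Since $\rho_g\in L^\infty_t(L^1\cap L^{5/3})$, the vector field on the left lies in $L^\infty_tW^{1,5/3}_{\rm loc}$. It is divergence free, and it is integrable against $|d|$. By \cite{DL}, $d$ is a renormalized solution. On bounded time intervals, (F3) therefore gives
\[
\|d(t)\|_1\le\int_0^t\|\na(V_g-V)\cdot\na_\xi f\|_1\,ds\le C\int_0^t\|d(s)\|_1\,ds .
\]
Hence $d=0$, and the convergence in (F4) holds without passing to a subsequence.

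\step{Step 2: The phase.}
For each $T$, $n^\hb_T\to n_T$ narrowly. By \eqref{eq:W1}, $\mu^\hb\to\mu$ narrowly. It follows that $(\na\Phi^\hb)^\ell\to(\na\Phi)^\ell$ locally uniformly for each $\ell$. By \eqref{eq:moll}, $\na\Phi^\hb\to\na\Phi$ in $L^{6/5}_{\rm loc}$.

\step{Step 3: The case $t<\infty$.}
Since $\|W_n\|_2\le M$, it suffices to test against $a\in\CT$. Let $\theta=(\log t)\Phi^\ell$ be the mollified classical phase. By Step 2, \eqref{eq:moll} and \eqref{eq:switch}, we may replace $(\log t_n)\Phi^{\hb_n}$ by $\theta$ in \eqref{eq:pair}. The error is at most $C(t)\ell^{1/2}+o(1)$. The resulting quantity is
\[
\iint\Gamma[\tilde\sigma(t_n)](z,\xi)\,\exp\Big(i\frac{\theta(\xi+\hb_nz/2)-\theta(\xi-\hb_nz/2)}{\hb_n}\Big)\,b(z,\xi)\,dz\,d\xi .
\]
The exponential converges to $e^{iz\cdot\na\theta(\xi)}$ uniformly on the support of $b$. By Step 1 and \eqref{eq:wig}, the integral tends to $\iint f(t,x+t\xi+\na\theta(\xi),\xi)\,a\,dx\,d\xi$. Letting $\ell\to0$ proves the claim.

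\step{Step 4: The case $t=\infty$.}
Fix $T$. By \eqref{eq:rate}, Step 3 and the triangle inequality,
\[
\limsup_{n\to\infty}\Big|\iint(W_n-f_+)\,a\Big|\ls T^{-1/6}\log(2T)+\Big|\iint(f_\sharp(T)-f_+)\,a\Big| .
\]
By Proposition \ref{prop:classical}, the right side tends to zero as $T\to\infty$.
\end{proof}

The map $t\mapsto f_\sharp(t)$ is weakly continuous on the compact interval $[1,\infty]$. So Proposition \ref{prop:weak} proves the last assertion of Theorem \ref{th:2}.

\subsection{The defect of strong convergence}
From now on, $\Wig[\gamma^\hb(0)]\to f_0$ strongly in $L^2$. The $L^2$ norms are conserved, so $\|W_n\|_2\to\|f_0\|_2$. Also, $\|f_\sharp(t)\|_2=\|f_0\|_2$ for finite $t$. Proposition \ref{prop:weak} thus gives
\begin{equation}\label{eq:finite}
\|W_n-f_\sharp(t)\|_2+\|f_\sharp(t_n)-f_\sharp(t)\|_2\to0\qquad\text{if }t_n\to t<\infty .
\end{equation}

\begin{lemma}\label{lem:defect}
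If $\hb_n\to0$ and $t_n\to\infty$ in $[1,\infty]$, then for every bounded continuous $\chi$,
\begin{equation}\label{eq:defect}
\lim_{n\to\infty}\iint\chi(\xi)|W_n-f_+|^2\,dx\,d\xi=\int\chi\,d\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi^\hb_t$ be the measure on $\R^6$ with density $h^3|(\CF_\hb\gamma^\hb_\sharp(t)\CF_\hb^*)(\xi,\xi')|^2$. By \eqref{eq:wig} and Plancherel's theorem,
\begin{equation}\label{eq:pi}
\iint\chi(\xi)\,|\Wig[\gamma^\hb_\sharp(t)]|^2\,dx\,d\xi=\int\chi\Big(\frac{\xi+\xi'}2\Big)d\pi^\hb_t .
\end{equation}
The phase in \eqref{eq:profile} does not affect $\pi^\hb_t$. Hence, with $\chi_j=e^{ik_j\cdot\xi}$, its characteristic function is
\[
\hat\pi^\hb_t(k_1,k_2)=Q(\tilde\sigma(t)),\qquad Q(\sigma):=h^3\Tr[\chi_1\sigma\chi_2\sigma].
\]
The potential in \eqref{eq:lens} commutes with $\chi_j$, so
\[
\frac d{dt}Q(\sigma(t))=t^{-2}h^3\Tr[\dot\chi_1\sigma\chi_2\sigma+\chi_1\sigma\dot\chi_2\sigma].
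\]
In \eqref{eq:kin}, the factor $\hat y$ stands on the far left or on the far right. By cyclicity of the trace, it is always adjacent to a factor $\sigma$. Thus \eqref{eq:HS} bounds the derivative by $C(|k_1|+|k_2|)t^{-3/2}$. The same calculation along the free flow joining $\sigma$ to $\tilde\sigma$ gives $|Q(\sigma)-Q(\tilde\sigma)|\ls(|k_1|+|k_2|)t^{-1/2}$. Therefore
\begin{equation}\label{eq:picauchy}
|\hat\pi^\hb_t(k_1,k_2)-\hat\pi^\hb_T(k_1,k_2)|\ls(|k_1|+|k_2|)\,T^{-1/2}\qquad(T\le t\le\infty),
\end{equation}
where the case $t=\infty$ uses Theorem \ref{th:1} (2).

For fixed $T$, \eqref{eq:finite} shows that $\Gamma^\hb:=\Gamma[\CF_\hb\gamma^\hb_\sharp(T)\CF_\hb^*]$ converges strongly in $L^2$ as $\hb\to0$. Consequently,
\[
\hat\pi^\hb_T(k_1,k_2)=(2\pi)^3\iint e^{i(k_1+k_2)\cdot\xi+i\hb(k_1-k_2)\cdot z/2}|\Gamma^\hb|^2dz\,d\xi\to\iint e^{i(k_1+k_2)\cdot\xi}f_\sharp(T)^2dx\,d\xi .
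\]
Now let $T\to\infty$, and use \eqref{eq:sq} and \eqref{eq:picauchy}. By L\'evy's continuity theorem, $\pi^{\hb_n}_{t_n}$ converges narrowly to the image of $\mu_2$ under $\xi\mapsto(\xi,\xi)$. By \eqref{eq:pi}, $\iint\chi W_n^2\to\int\chi\,d\mu_2$. Since $W_n\rightharpoonup f_+$, expanding the square and using \eqref{eq:mu2} proves \eqref{eq:defect}.
\end{proof}

\subsection{Proof of Theorem \ref{th:2}}
By \eqref{eq:sq} and Proposition \ref{prop:classical}, we also have
\begin{equation}\label{eq:cldefect}
\lim_{t\to\infty}\iint\chi(\xi)|f_\sharp(t)-f_+|^2\,dx\,d\xi=\int\chi\,d\lambda .
\end{equation}

Let $\varepsilon>0$. Since $\lambda$ is singular, there is a compact Lebesgue-null set $S_0$ with $\lambda(\R^3\setminus S_0)<\varepsilon$. Take an open set $O\supset S_0$ with $|O|<\varepsilon$. Choose a continuous $\chi$ with $0\le\chi\le1$, $\chi=0$ on $S_0$, and $\chi=1$ outside $O$. Then $\int\chi\,d\lambda<\varepsilon$. For $1\le p<2$, bounded $\Omega\subset\R^6$ and $u\in L^2$, H\"older's inequality gives
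\begin{equation}\label{eq:holder}
\|u\|_{L^p(\Omega)}\le C(\Omega)\Big(\varepsilon^{\frac1p-\frac12}\|u\|_2+\|\chi^{1/2}u\|_2\Big).
\end{equation}

Applying \eqref{eq:holder} to $u=f_\sharp(t)-f_+$ and using \eqref{eq:cldefect}, we see that $f_\sharp(t)\to f_+$ in $L^p_{\rm loc}$ for $p<2$. These functions are uniformly bounded, so the convergence holds for all $p<\infty$. Together with Lemma \ref{lem:apriori} and Proposition \ref{prop:classical}, this proves the assertions about \eqref{VP}.

To prove (1), it suffices by compactness to consider sequences $\hb_n\to0$ and $t_n\to t\in[1,\infty]$. If $t<\infty$, we use \eqref{eq:finite}. If $t=\infty$, then \eqref{eq:defect} and \eqref{eq:cldefect} give, for $\chi\ge0$,
\begin{equation}\label{eq:last}
\limsup_{n\to\infty}\iint\chi\,|W_n-f_\sharp(t_n)|^2\,dx\,d\xi\le4\int\chi\,d\lambda .
\end{equation}
Now \eqref{eq:holder} yields \eqref{eq:main}, because $\varepsilon$ is arbitrary.

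If $\mu_\sg=0$, then $\lambda=0$, and \eqref{eq:finite} and \eqref{eq:last} with $\chi=1$ give uniform convergence in $L^2(\R^6)$. Conversely, \eqref{eq:defect} with $t_n=\infty$ gives
\[
\lim_{\hb\to0}\|\Wig[\gamma^\hb_+]-f_+\|_2^2=\lambda(\R^3),
\]
which is positive if $\mu_\sg\ne0$. This proves (2). Finally, (3) is Proposition \ref{prop:axi}. \qed

\end{document}
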